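# Knotted manifolds and Hilbert's tenth problem over the rationals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the finiteness question in the Knotting Problem: does a given closed manifold $N$ have only finitely many isotopy classes of embeddings into $S^m$? Let $N$ be connected and orientable, and suppose it embeds in codimension at least 3. We give a necessary and sufficient condition for finiteness in every even codimension, and in odd codimension when one Pontryagin class vanishes. The condition concerns the rational points of an explicit variety, and every system of homogeneous quadratic equations occurs. In particular:

**Theorem.** *Let $k\ge70$, $n\ge 2k+70$ and $n\equiv2 \pmod 4$. Deciding whether a closed simply connected $n$-manifold $N\subset\mathbb R^{n+2}$ has infinitely many isotopy classes of embeddings into $S^{n+k}$ is equivalent to Hilbert's tenth problem over $\mathbb Q$.*

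The main step is a realization theorem: the rational invariants attained by embeddings form a set that is open in the congruence topology.

## 1. Introduction

The Knotting Problem asks for a description of the set $E^m(N)$ of isotopy classes of embeddings of a manifold $N$ into $S^m$. The first thing one wants to know about this set is whether it is finite. Cencelj, Repovš and M. Skopenkov posed this question for arbitrary $N$ and $m$ [CRS12, §7, problem (iv)]. We show that it is a question about rational points on algebraic varieties.

Manifolds and embeddings are smooth. In our results $N$ is closed, connected and oriented, its dimension is $n\ge3$, and the codimension is $k=m-n\ge3$.

**Knots, links and knotted tori.** Haefliger proved that $E^m(S^n)$ is infinite exactly when $4\mid n+1$ and $2m\le3n+3$ [Hae66]. Crowley, Ferry and M. Skopenkov treated disjoint unions of spheres [CFS14]. For $N=S^p\times S^q$ and $m>2p+q+2$, a criterion was found in the 2-metastable range in [CRS12], and below that range in [Sko15]. In all these cases the embeddings form a finitely generated abelian group, and one computes its rank.

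**Arbitrary manifolds.** In the metastable range $2m\ge3n+4$ the classification is a problem of stable homotopy theory [Hae63]. Below this range the closest result to ours is due to Fresse, Turchin and Willwacher [FTW20]; see also [Abr25]. For manifolds immersed in $\mathbb R^{m-2}$, they construct a finite-to-one invariant of embeddings modulo immersions, with values in the Maurer–Cartan set of a graph complex. They observe that the Maurer–Cartan equation can be nonlinear, and they suggest that their invariant might be expressed through the complement. To decide finiteness, one must also know which values of such an invariant are attained.

In §§2–3 we construct, from the rational differential forms on $N$, a finite system of polynomial equations over $\mathbb Q$. Denote its set of rational solutions by $Z=Z(N,m)$. Our main practical result is the following criterion.

**Theorem 1.1.** *Suppose that $N$ embeds into $S^m$. If $k$ is odd, suppose also that the normal Pontryagin class $\bar p_{(k-1)/2}(N)$ is rationally zero. Then $E^m(N)$ is infinite if and only if*

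(a) *$H^{4i-1}(N;\mathbb Q)\ne0$ for some $i\ge k/2$, or*

(b) *$Z(N,m)$ contains a nonzero point.*

Under these assumptions the equations are weighted homogeneous. So (b) asks for a rational point of a weighted projective variety. For $n\le2k-3$ the equations are linear, and the criterion involves only Betti numbers (§8). Shortly beyond this range they become arbitrarily hard.

**Hilbert's tenth problem.** Call a pair $(n,m)$ *admissible* if $k\ge70$, $n\ge2k+70$, and

- either $n\equiv2\pmod 4$,
- or $n\le3k$ and $n\not\equiv3\pmod4$.

We also call the pair $(29,39)$ admissible. Up to constants, the second alternative covers the whole 2-metastable range $\frac43n\le m\le\frac32n$, except for $n\equiv3\pmod 4$, where (a) always holds.

In algorithmic statements, a submanifold of Euclidean space is given by polynomial equations and inequalities with integer coefficients.

**Theorem 1.2.** *Fix an admissible pair $(n,m)$.*

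(a) *For any integral quadratic forms $Q_1,\dots,Q_s$ in $r$ variables there is a closed simply connected $n$-manifold $N\subset\mathbb R^{n+2}$ such that $E^m(N)$ is infinite if and only if the forms have a common zero in $\mathbb Q^r-\{0\}$.*

(b) *Each of the following problems reduces algorithmically to the other:*

- *given a closed simply connected $n$-manifold $N\subset\mathbb R^{n+2}$, decide whether $E^m(N)$ is infinite;*
- *given a polynomial with integer coefficients, decide whether it has a rational zero.*

The second problem is Hilbert's tenth problem over $\mathbb Q$. Its undecidability is the main theorem of the recent preprint [OAI26]; see also [Sun26]. That theorem is used only in the next statement.

**Corollary 1.3.** *For admissible $(n,m)$, no algorithm decides whether $E^m(N)$ is finite, even for closed simply connected $n$-manifolds $N\subset\mathbb R^{n+2}$.*

By contrast, for simply connected manifolds one can decide whether two *given* embeddings are isotopic [NW99]. Existence of embeddings is known to be undecidable for manifolds with boundary in certain dimensions [MW18]. That result does not apply here, since our manifolds come with an embedding.

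**Example.** Apply the construction of §7 to the forms $x^2-y^2$ and $x^2-2y^2$. We get two simply connected 29-manifolds with isomorphic integral homology and isomorphic real cohomology rings. The first has infinitely many embeddings into $S^{39}$ up to isotopy, and the second has finitely many.

**Methods.** The reduction of embeddings to the homotopy theory of their complements is due to Browder and Wall [Br68, Wa70]. Rational models of complements were studied, under an unknotting condition, in [LS05]. Our equations come from the deformation theory of [SS12, GM90]. The use of arithmetic groups in finiteness statements goes back to Sullivan [Sul77]. The main new ingredient is the realization result, Theorem 2.1(b).

**Organization of the paper.** In §2 we state the main theoretical result, Theorem 2.1. In §3 we define the equations and the invariant. The two parts of Theorem 2.1 are proved in §4 and §5. We deduce Theorem 1.1 in §6 and Theorem 1.2 in §7. Section 8 contains remarks and open problems. The Appendix contains the surgery arguments.

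## 2. The main idea

**Exteriors.** Let $\nu$ be an oriented $k$-plane bundle over $N$ with zero Euler class. The normal bundle of any embedding $N\to S^m$ is of this kind. Denote by $T$ the disc bundle, by $X=\partial T$ the sphere bundle, and by $\pi:X\to N$ the projection. By the Gysin sequence, $\pi_*$ is onto in homology, and its kernel in $H_{j+k-1}(X)$ is $H_j(N)$.

An *exterior* is a map $\varphi:X\to C$ to a simply connected CW complex such that

- $H_i(C)=0$ for $i\ge m-1$;
- in degrees below $m-1$, the map $\varphi_*$ takes $\operatorname{Ker}\pi_*$ isomorphically onto $\tilde H_*(C)$.

These conditions imply that the homotopy pushout $T\cup_XC$ is homotopy equivalent to $S^m$. An embedding $g:T\to S^m$ has the exterior $X\to S^m-\operatorname{Int}gT$.

Two exteriors are *equivalent* if they differ, up to homotopy, by a homotopy equivalence of the targets. They are *rationally equivalent* if this holds after rationalizing the targets.

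**Normal data.** A *normal datum* $\Theta$ consists of

- a bundle $\nu$ as above;
- a homotopy class $\theta$ of stable framings of the oriented manifold $T$;
- if $k$ is even, a class $t\in H^{k-1}(X;\mathbb Z)$ taking the value 1 on the fibre.

An exterior $\varphi$ determines a class $t(\varphi)$ of the last kind, namely the one that comes from $H^{k-1}(C)\cong\mathbb Z$.

Denote by $E(\Theta)$ the set of isotopy classes of orientation-preserving embeddings $T\to S^m$ that induce $\theta$ from the standard stable framing of $S^m$ and, for even $k$, satisfy $t(\varphi)=t$.

**Notation.**

(a) $A$ is the algebra of rational polynomial forms on a triangulation of $N$, and $H=H^*(N;\mathbb Q)$.

(b) $V$ is the graded vector space with $V_{k-2+j}=H_j(N;\mathbb Q)$ for $0\le j<n$, and zero in other degrees. The class of a point is $\mu\in V_{k-2}$.

(c) $L=\bigoplus_{w\ge1}L^w$ is the free graded Lie algebra on $V$, decomposed by word length. Its part of degree $i$ is $L_i$, and $A^j\otimes L_i$ has degree $j-i$.

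(d) $\omega=\sum e_i\otimes v_i\in A\otimes V$. Here $\{v_i\}$ is a homogeneous basis of $V$, and the closed forms $e_i$ represent the dual basis of $H^{<n}$.

(e) For $i=1,2$,
$$\mathcal T^i=\Big\{x\in\bigoplus\nolimits_jH^j\otimes L_{j-i}\ :\ \int_N[\omega,x]=0\Big\}.$$
Elements of $H\otimes L^w$ have *weight* $w$.

By Poincaré duality, $\mathcal T^i$ is isomorphic to the kernel of the bracket $V\otimes L\to L$ in degree $m-2-i$. In particular it is finite-dimensional.

In §3 we construct a polynomial map $\kappa:\mathcal T^1\to\mathcal T^2$ and an equivalence relation $\sim$ on its zeros. For odd $k$, let $Z$ be the set of rational zeros of $\kappa$. For even $k$, let $Z$ be the set of those rational zeros whose component in $H^{k-1}\otimes\mu$ vanishes.

Our main theoretical result needs no assumption on Pontryagin classes.

**Theorem 2.1.** *For each normal datum $\Theta$ there is a map $\chi:E(\Theta)\to Z/\!\sim$ with the following properties.*

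(a) *All fibres of $\chi$ are finite.*

(b) *If the class of $x_0\in Z$ lies in the image of $\chi$, then there is a lattice $\Gamma\subset\mathcal T^1$ of full rank such that the class of every $x\in Z\cap(x_0+\Gamma)$ lies in the image.*

**Sketch of the proof.** The invariant $\chi$ is the rational type of the exterior. We describe an exterior by a simplicial group that is free nilpotent in each degree. Its attaching maps then form an integer point of an algebraic variety.

Rationally equivalent exteriors lie in one orbit of a unipotent group. The integer points of that group are cocompact, and this gives (a).

For (b), we let the attaching maps depend polynomially on $x$. When $x$ is congruent to $x_0$ they remain integral, and a prescribed finite quotient of the simplicial group stays the same. This quotient detects the only obstruction to realizing the new exterior by an embedding.

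## 3. The invariant

**A model of the sphere bundle.** Put $A'=A\oplus tA$, where $t$ is closed of degree $k-1$ and $t^2=p$. For even $k$ we set $p=0$. For odd $k$ we let $p\in A$ represent $\frac14\bar p_{(k-1)/2}(N)$, and we take $p=0$ if this class vanishes.

For any normal datum, $A'$ is a model of $X$ over $A$. For even $k$, send $t$ to a form representing the given class $t$, and apply the Leray–Hirsch theorem. For odd $k$, half of the vertical Euler class of $X$ has square $\pi^*[p]$. So the free extension $A[t,u]$ with $du=t^2-p$ maps quasi-isomorphically both to $A'$ and to the forms on $X$. We fix these choices for each $\Theta$.

**Lie models.** For a differential Lie algebra $M$ in positive degrees, let $\langle M\rangle$ be the simplicial set of Maurer–Cartan elements of $\Omega_\bullet\otimes M$. Here $\Omega_i$ is the algebra of polynomial forms on the $i$-simplex. We use two standard facts.

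(R1) A simply connected rational space with $\tilde H_{i+1}\cong V_i$ is equivalent to $\langle L,\partial\rangle$ for a differential with $\partial V\subset L^{\ge2}$. The projection $L\to V$ induces the identification of its homology with $V$. Homotopy equivalences between such spaces are induced by isomorphisms of differential Lie algebras [FHT01, §§22, 24].

(R2) Homotopy classes of maps $X\to\langle M\rangle$ correspond to gauge classes of Maurer–Cartan elements of $A'\otimes M$, naturally in $M$ [GM88, Ber15]. Since $X$ is a finite complex, $M$ need not have finite type.

**Definition of a solution.** A *solution* is a pair $(\partial,\tau)$, where $\partial$ is a derivation of $L$ that lowers the degree by one, $\partial V\subset L^{\ge2}$, and
$$\tau=\alpha+t(\omega+\beta),\qquad\alpha\in A\otimes L,\quad\beta\in A\otimes L^{\ge2},$$
is an element of degree 1. We require
$$\partial^2=0,\qquad d\tau+\partial\tau+\tfrac12[\tau,\tau]=0.\tag{1}$$
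Two solutions are *equivalent* if some isomorphism $(L,\partial)\to(L,\partial')$ takes $\tau$ to an element gauge equivalent to $\tau'$.

A solution gives a map $X\to\langle L,\partial\rangle$. Its effect on rational homology is described by the length one part $\alpha_1+t\omega$ of $\tau$.

Conversely, every exterior $\varphi$ gives a solution by (R1) and (R2). Indeed, by the condition on $\operatorname{Ker}\pi_*$, the generators of the Lie model can be identified with $V$ so that the coefficient of $t$ in length one is cohomologous to $\omega$. A gauge transformation makes it equal to $\omega$.

Two exteriors are rationally equivalent if and only if their solutions are equivalent. For even $k$, the coefficient of $\mu$ in $[\alpha_1]$ pulls back to the rational class $t(\varphi)-t$.

**Reduction to finitely many unknowns.** In the differential Lie algebra $\operatorname{Der}L\ltimes(A'\otimes L)$ consider the subalgebra $\mathfrak g=\bigoplus_{w\ge1}\mathfrak g(w)$, where
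$$\mathfrak g(w)=\operatorname{Hom}(V,L^{w+1})\oplus(A\otimes L^w)\oplus(tA\otimes L^{w+1}).$$
We call $w$ the weight, and we give $t\omega$ the weight 0. In each degree only finitely many weights occur. The bracket adds weights, except that terms containing $t^2=p$ gain an additional weight 2.

For $z=(\partial,\alpha,t\beta)\in\mathfrak g^1$, equations (1) say that
$$F(z):=dz+\tfrac12[t\omega+z,\,t\omega+z]=0.$$
Let $D$ be the weight-preserving part of $d+[t\omega,\cdot\,]$. It is the twisted differential of the case $p=0$, so $D^2=0$. Write $F(z)=Dz+\Phi(z)$. Then $\Phi(z)$ has no component of weight 1, and its component of weight $w$ depends only on the components of $z$ of smaller weight.

**Lemma 3.1.** *For $i=1,2$, the projection $\mathfrak g\to A\otimes L$ induces an isomorphism $H^i(\mathfrak g,D)\cong\mathcal T^i$.*

*Proof.* The operator $D$ is the sum of $d$, the map $\partial\mapsto\pm t\,\partial\omega$, and the map $\alpha\mapsto[t\omega,\alpha]$. So the kernel of the projection is a subcomplex. The map $\partial\mapsto[\partial\omega]$ is an isomorphism $\operatorname{Hom}(V,L^{\ge2})\to H^{<n}\otimes L^{\ge2}$. Hence the cohomology of the subcomplex is $tH^n\otimes L^{\ge2}$. Up to sign, the connecting homomorphism is $x\mapsto\int_N[\omega,x]$. It is onto, because $L^{\ge2}=[V,L]$. ∎

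**Definition of $\kappa$.** We follow Kuranishi's method; cf. [GM90]. Choose a splitting $\mathfrak g=\mathcal H\oplus D\mathfrak g\oplus\mathcal B$ that respects degree and weight and satisfies $\mathcal H\oplus D\mathfrak g=\operatorname{Ker}D$. Identify $\mathcal H^i$ with $\mathcal T^i$ for $i=1,2$. Let $h$ invert $D:\mathcal B\to D\mathfrak g$ and vanish on $\mathcal H\oplus\mathcal B$.

For $x\in\mathcal T^1$, the equation
$$z=x-h\Phi(z)$$
determines $z=z(x)$ by induction on the weight, as a polynomial in $x$. Let $\kappa(x)$ be the $\mathcal H$-component of $\Phi(z(x))$.

**Lemma 3.2.** (a) *The element $z(x)$ is a solution if and only if $\kappa(x)=0$. This holds with coefficients in any commutative $\mathbb Q$-algebra.*

(b) *Every solution is equivalent to some $z(x)$, where the weight one component of $x$ is $[\alpha_1]$.*

*Proof.* (a) Put $F=F(z(x))$. We have $F=(1-Dh)\Phi(z(x))\in\kappa(x)+\mathcal B$. So $F=0$ implies $\kappa(x)=0$. Conversely, if $\kappa(x)=0$, then $F\in\mathcal B$. By the Bianchi identity $dF+[t\omega+z(x),F]=0$, a nonzero component of $F$ of lowest weight would be $D$-closed. But $D$ is injective on $\mathcal B$. Hence $F=0$.

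(b) An element $g\in\mathfrak g^0(w)$ consists of a derivation, which exponentiates to an automorphism of $L$, and a gauge parameter. Applying both changes $z$ by $-Dg$ plus terms of greater weight. By induction on $w$ we achieve $z\in\mathcal H\oplus\mathcal B$, without changing $[\alpha_1]$. If $x$ is the $\mathcal H$-component of $z$, then $z=x+hDz=x-h\Phi(z)$. ∎

**Definition of $\chi$.** Write $x\sim x'$ if the solutions $z(x)$ and $z(x')$ are equivalent. To an element of $E(\Theta)$ assign the solution given by its exterior, and then the class of a point $x$ provided by Lemma 3.2(b). This point belongs to $Z$, since for even $k$ we have $t(\varphi)=t$.

For $\lambda\in\mathbb Q$, let $\lambda*x$ be obtained by multiplying the weight $w$ component of $x$ by $\lambda^w$.

**Lemma 3.3.** *Assume that $p=0$. Then $\lambda*Z\subset Z$. If $x\in Z$ is nonzero, then the points $\lambda*x$ with $\lambda>0$ are pairwise inequivalent.*

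*Proof.* Now $\Phi(z)=\frac12[z,z]$ respects weights, so $\kappa(\lambda*x)=\lambda*\kappa(x)$. For the second assertion it suffices to prove the following: if $x\sim x'$, and neither point has components of weight below $w$, then their components of weight $w$ coincide.

Let $(\partial,\tau)$ and $(\partial',\tau')$ be the corresponding solutions. Write $\tau'=e^g\cdot\psi\tau$, where $\psi$ is an isomorphism and $g$ is a gauge parameter. Comparing the coefficients of $t$ in length one shows that $\psi$ is the identity modulo $L^{\ge2}$.

Reduce modulo the ideal $tA$ and modulo $L^{>w}$. The differential $\partial'$ becomes zero. The elements $\psi\tau$ and $\tau'$ become central cocycles $\alpha_w$ and $\alpha'_w$, which represent the weight $w$ components of $x$ and $x'$. Therefore
$$\alpha'_w-\alpha_w=-\sum_{i\ge0}\frac{\operatorname{ad}_g^i(dg)}{(i+1)!}.$$
The left side has length $w$, so $dg$ has no terms of smaller length. Hence the right side equals $-dg$, which is exact. ∎

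## 4. Completeness of the invariant up to finite ambiguity

In this section we prove Theorem 2.1(a). It follows at once from Lemmas 4.1(a) and 4.2. Denote by $[X,\theta]\in\Omega^{fr}_{m-1}(X)$ the framed bordism class of the identity map.

**Surgery Lemma 4.1.** *Let $\theta$ be a stable framing of $T$ and let $\varphi:X\to C$ be an exterior. Consider the orientation-preserving embeddings $T\to S^m$ that induce $\theta$ and have exterior equivalent to $\varphi$.*

(a) *They form finitely many isotopy classes.*

(b) *Such an embedding exists if and only if $\varphi_*[X,\theta]=0$ in $\Omega^{fr}_{m-1}(C)$.*

This is a framed form of the Browder–Wall theory. We prove it in the Appendix.

**Lemma 4.2.** *Each rational equivalence class of exteriors contains only finitely many equivalence classes.*

**Simplicial groups.** We recall Kan's description of CW complexes [Kan59]. A complex $C$ with one vertex is equivalent to the classifying space $\overline WF$ of a free simplicial group $F$. Each $(i+1)$-cell of $C$ contributes a free generator $e\in F_i$, also called a *cell*, together with its degeneracies. Here $d_je=1$ for $j>0$, and $d_0e$ is a cycle of the Moore complex representing the attaching map. The Moore complex of the abelianization of $F$ is the reduced cellular chain complex of $C$, shifted by one. The same description holds relative to a subcomplex.

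Let $\gamma_*$ denote the lower central series. By Curtis's connectivity theorem [Cur65], there is a number $s>m+1$ such that $\gamma_{s+1}F$ is $(m+1)$-connected for every connected free simplicial group $F$. Fix such an $s$ for §§4–5.

Put $\Lambda=F/\gamma_{s+1}F$. Let $\Lambda_{\mathbb Q}$ be its degreewise Malcev completion, which we identify with its Lie algebra. For simply connected $C$, the map $C\to\overline W\Lambda$ is $(m+2)$-connected. Filtering by the lower central series shows that $\overline W\Lambda\to\overline W\Lambda_{\mathbb Q}$ is a rationalization.

*Proof of Lemma 4.2.* We regard exteriors as inclusions. The proof has three steps.

(1) *All exteriors have the same relative chain complex.* For each exterior, $\pi_*\circ\partial$ identifies $H_i(C,X)$ with $H_{i-1}(N)$ for $2\le i<m$. Also $\partial$ identifies $H_m(C,X)$ with $H_{m-1}(X)=\mathbb Z$.

Take a finite $n$-dimensional CW model of $N$ with one vertex. Let $K$ be its reduced chain complex, shifted up by one, plus a summand $\mathbb Z$ in degree $m$. We claim that $(C,X)$ is equivalent to a relative CW complex with chain complex $K$, compatibly with these identifications.

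Attach 2-cells to $X$ along lifts of the 1-cells of $N$. The result $C^2$ is simply connected and admits a map to $C$ under $X$. This map is 2-connected, because $H_2(X)\to H_2(C)$ is onto.

Suppose that an $i$-connected map $C^i\to C$ has been constructed, with relative chain complex $K_{\le i}$ and with the prescribed map on homology. The Hurewicz theorem and the sequence of the triple give
$$0\to H_{i+1}(C,X)\to\pi_{i+1}(C,C^i)\to\partial K_{i+1}\to0.$$
Since $\partial K_{i+1}$ is free, there is a surjection $K_{i+1}\to\pi_{i+1}(C,C^i)$ that covers $\partial$ and is the prescribed map on cycles. Attach $(i+1)$-cells accordingly. The final map $C^m\to C$ is a homology isomorphism, which proves the claim.

Replace $X$ by a finite reduced simplicial set, and let $G$ be its Kan loop group. Each exterior now gives a free extension $G\subset F$ with the same set of cells. So the groups $\Lambda_i$ and their degeneracies are the same for all exteriors, and only the face operators vary. Abelianizing and killing $G$ gives a surjection $\Lambda\to\bar K$ onto a fixed simplicial abelian group, whose Moore complex is the shifted complex $K$.

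(2) *Rationally equivalent exteriors lie in one orbit of a unipotent group.* Let $U(\mathbb Q)$ consist of the sequences of automorphisms of the groups $(\Lambda_{\mathbb Q})_i$ that commute with degeneracies, fix the image of $G$, and induce the identity on $\bar K_{\mathbb Q}$.

Such a sequence $u$ is specified by the elements $e^{-1}u(e)\in\operatorname{Ker}(\Lambda_{\mathbb Q}\to\bar K_{\mathbb Q})$, one for each cell $e$, and these are arbitrary. It acts unipotently on the abelianizations, hence on the Lie algebras. Thus $U$ is a unipotent algebraic group over $\mathbb Q$. It acts on systems of face operators by conjugation.

Let $C$ and $C'$ be rationally equivalent. Then there is a map $C\to\overline W\Lambda'_{\mathbb Q}$ under $X$. It is represented by a simplicial homomorphism $F\to\Lambda'_{\mathbb Q}$ under $G$.

The induced endomorphism of $K\otimes\mathbb Q$ is the identity on homology, because it commutes with the boundary maps to $H_*(X;\mathbb Q)$. So it is chain homotopic to the identity. Lift this homotopy, relative to $G$, along the fibration $\Lambda'_{\mathbb Q}\to\bar K_{\mathbb Q}$. We obtain a homomorphism that induces the identity on $\bar K_{\mathbb Q}$. Its extension to $\Lambda_{\mathbb Q}$ is an element of $U(\mathbb Q)$ that takes the face operators of $\Lambda$ to those of $\Lambda'$.

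(3) *Counting integer points of an orbit.* Let $U_{\mathbb Z}$ consist of those $u$ for which $u(e)\in\Lambda$ for all cells $e$. Such a $u$ is bijective on the abelianization of each $\Lambda_i$, so it is an automorphism of $\Lambda_i$. Thus $U_{\mathbb Z}$ is a discrete Zariski dense subgroup of $U(\mathbb R)$. By Malcev's theorem [Rag72, Ch. II], $U(\mathbb R)=U_{\mathbb Z}\cdot P$ for some compact set $P$.

A system of face operators is determined by its part in degrees at most $m$. So it is a point of a finite-dimensional space of linear maps. The integral systems preserve the lattices spanned by $\log\Lambda_i$, and so they form a closed discrete set.

Fix one integral system $\sigma$. Every integral point of $U(\mathbb Q)\sigma$ is taken by an element of $U_{\mathbb Z}$ to one of the finitely many integral points of $P\sigma$. Hence the exteriors in a rational class give finitely many simplicial groups $\Lambda$, up to isomorphism under $G$.

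Finally, an isomorphism $\Lambda\cong\Lambda'$ under $G$ gives a map $C\to\overline W\Lambda'$. By the choice of $s$, it lifts to a map $C\to C'$ under $X$. Any map of exteriors under $X$ is a homology isomorphism, and hence an equivalence. ∎

## 5. Realization of the invariant

In this section we prove Theorem 2.1(b). First we relate Lie models to simplicial groups.

For a nilpotent differential Lie algebra $M$ in positive degrees, let $\mathfrak h(M)$ be the simplicial Lie algebra of 0-cocycles of $\Omega_\bullet\otimes M$; cf. [Ber20, §3]. It is also a simplicial group, by the Campbell–Hausdorff formula. We need three properties.

(i) *There is a natural equivalence $\langle M\rangle\simeq\overline W\mathfrak h(M)$.* Indeed, the simplicial group $(\Omega_\bullet\otimes M)^0$ is contractible. It acts on $\langle M\rangle$ by gauge transformations. The action is transitive, because a flat connection on a simplex is gauge trivial. The stabilizer of zero is $\mathfrak h(M)$.

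(ii) *The functor $\mathfrak h$ is exact.* Indeed, $\Omega_i\otimes M$ has no cohomology in nonnegative degrees, so every 0-cocycle is a coboundary.

(iii) *The natural map $\operatorname{Lie}^j\mathfrak h(V)\to\mathfrak h(L^j)$ is a weak equivalence.* Here $\operatorname{Lie}^j$ is the length $j$ part of the degreewise free Lie algebra. Indeed, closed $a$-forms make up a $K(\mathbb Q,a)$, and the wedge product represents the cup product. So $\mathfrak h(V)^{\otimes j}\to\mathfrak h(V^{\otimes j})$ is a weak equivalence. It is equivariant for the symmetric group, and we pass to the Lie summands.

We also need finite quotients that detect bordism classes. Denote by $\Lambda^\ell$ the simplicial subgroup generated by the $\ell$-th powers.

**Lemma 5.1.** *Let $C$ be a finite simply connected complex with $H_{m-1}(C;\mathbb Q)=0$. For sufficiently divisible $\ell$, the map $C\to B_\ell:=\overline W(\Lambda/\Lambda^\ell)$ is injective on $\Omega^{fr}_{m-1}$.*

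*Proof.* We may replace $C$ by $B=\overline W\Lambda$. Finitely generated nilpotent groups are good in the sense of Serre [Ser97, I.2.6]. This implies that
$$\varinjlim_\ell H^*(\Lambda_i/\Lambda_i^\ell;J)\cong H^*(\Lambda_i;J)$$
for every finite abelian group $J$. The spectral sequence of a simplicial group then gives $\varinjlim H^*(B_\ell;J)\cong H^*(B;J)$.

The group $\Omega^{fr}_{m-1}(B)$ is finite. If $e$ is its order, it embeds into $\Omega^{fr}_{m-1}(B;\mathbb Z/e)$. Consider the cohomology theory
$$\mathcal E^j(Y)=\operatorname{Hom}\big(\Omega^{fr}_j(Y;\mathbb Z/e),\mathbb Q/\mathbb Z\big).$$
Its coefficient groups are finite and vanish in negative degrees. By the Atiyah–Hirzebruch spectral sequence, $\varinjlim\mathcal E^{m-1}(B_\ell)\cong\mathcal E^{m-1}(B)$. The latter group is finite, so $\mathcal E^{m-1}(B_\ell)\to\mathcal E^{m-1}(B)$ is onto for sufficiently divisible $\ell$. Dualizing proves the lemma. ∎

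*Proof of Theorem 2.1(b).* Let $\varphi_0:X\to C_0$ be the exterior of an element of $E(\Theta)$ whose invariant is the class of $x_0$. Model $C_0$ by a free simplicial group $F$ with finitely many cells, all in degrees $1,\dots,m-2$. Let $Q$ be its abelianization. Represent $\varphi_0$ by a simplicial map $X\to\overline WF$.

Fix a number $\ell$ that satisfies Lemma 5.1 for $C_0$ and annihilates the torsion of $H_*(C_0)$ and of $H^{k-1}(X)$.

Let $R$ be the ring of polynomials on $\mathcal T^1$ modulo the equations of $Z$, and let $I\subset R$ be the ideal of $x_0$. By Lemma 3.2(a), $z(x)$ is a solution over $R$. It gives a differential on $M_R=(L/L^{>s})\otimes R$ and a homotopy class $X\to\overline W\mathfrak h(M_R)$. For $x\in Z$ denote the specialization of $M_R$ by $M_x$.

By the choice of $\varphi_0$, there is a homomorphism $f:\Lambda_{\mathbb Q}\to\mathfrak h(M_{x_0})$, compatible up to homotopy with the maps from $X$, that induces a weak equivalence $Q\otimes\mathbb Q\to\mathfrak h(V)$. Filter the source by the lower central series and the target by word length. By (ii) and (iii), $f$ is a weak equivalence on each graded piece.

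(1) *Deforming the attaching maps.* Put $\Lambda_R=\Lambda_{\mathbb Q}\otimes R$, with the same degeneracies. We construct $R$-linear face operators that make $\Lambda_R$ a simplicial Lie algebra, and an $R$-linear simplicial homomorphism $f_R:\Lambda_R\to\mathfrak h(M_R)$, such that

- at $x_0$ they specialize to the given face operators and to $f$;
- on the first graded pieces they are constant, that is, obtained by tensoring with $R$.

The second condition implies that they are constant on all graded pieces.

Suppose this is done on the subalgebra generated by the cells of degree at most $i$. Let $K_R$ be the mapping cone of the resulting map of Moore complexes, and let $K_0$ be its specialization at $x_0$. These complexes have finite filtrations, and $\operatorname{gr}^jK_R=\operatorname{gr}^jK_0\otimes R$. Moreover $H_i(\operatorname{gr}^jK_0)=0$, because $\operatorname{gr}^jf$ is a weak equivalence and the subalgebra contains everything in degrees at most $i$.

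For a cell $e$ of degree $i+1$, the pair $(d_0e,f(e))$ is an $(i+1)$-cycle of $K_0$. Together with its constant image in $\operatorname{gr}^1K_0\otimes R$, it gives a cycle in the target of the surjection
$$K_R\to K_0\times_{\operatorname{gr}^1K_0}(\operatorname{gr}^1K_0\otimes R).$$
The kernel of this surjection is filtered with quotients $\operatorname{gr}^jK_0\otimes I$, $j\ge2$. So the kernel has no homology in degree $i$, and the cycle lifts to a cycle of $K_R$. The lift defines $d_0e$ and $f_R(e)$ over $R$, and the other faces of $e$ remain trivial. This completes the induction.

The map $f_R$ is a weak equivalence, since it is one on the graded pieces. So we obtain a homotopy class $X\to\overline W\Lambda_R$. The specialization $\overline W\Lambda_R\to\overline W\Lambda_{\mathbb Q}$ is a Kan fibration. Hence this class has a simplicial representative that specializes at $x_0$ exactly to the map induced by $\varphi_0$.

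(2) *Choosing the lattice.* The face operators and the map from $X$ are specified by finitely many elements $y\in(\Lambda_R)_i$. Their values $y(x_0)$ lie in the integral groups $\Lambda_i$.

The subgroup $\Lambda_i^\ell$ has finite index in $\Lambda_i$, so $\log\Lambda_i^\ell$ contains an additive lattice of full rank [Rag72, Ch. II]. In a basis of this lattice, the coordinates of $\log\big(y(x_0)^{-1}y(x)\big)$ are rational polynomials in $x$ that vanish at $x_0$. Choose $\Gamma$ so that all these polynomials take integer values on $x_0+\Gamma$.

Now let $x\in Z\cap(x_0+\Gamma)$. Then $y(x)\in y(x_0)\Lambda_i^\ell$ for every $y$. So the face operators at $x$ preserve the integral groups and make them into a simplicial group $\Lambda(x)$. We also get a map $X\to\overline W\Lambda(x)$. The abelianization of $\Lambda(x)$ is $Q$. Its quotient by the $\ell$-th powers is $\Lambda/\Lambda^\ell$, with the same map $X\to B_\ell$ as before.

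By the choice of $s$, the attaching cycles of $\Lambda(x)$ lift, cell by cell, to attaching cycles of a free simplicial group $F(x)$. The map from $X$ lifts as well. We obtain
$$\varphi_x:X\to C_x:=\overline WF(x).$$
The space $C_x$ is simply connected and has the same cellular chain complex as $C_0$.

The map $C_x\to\langle M_x\rangle$ given by $f_R$ lifts to $\langle L,\partial(x)\rangle$, since these two simplicial sets agree in degrees up to $s$. The lift is a rational homology isomorphism and is compatible with the maps from $X$. Thus the rationalization of $\varphi_x$ is the map given by the solution $z(x)$.

(3) *The map $\varphi_x$ is an exterior, and $t(\varphi_x)=t$ for even $k$.* The chain maps induced by $\varphi_x$ and $\varphi_0$ are congruent modulo $\ell$. So they differ by $\ell\psi$ for some chain map $\psi$.

On $\operatorname{Ker}\pi_*$ the maps $\varphi_{x*}$ and $\varphi_{0*}$ agree rationally, because both are given by $t\omega$. Hence $\psi_*$ takes torsion values there. By the choice of $\ell$, the two maps agree on $\operatorname{Ker}\pi_*$ integrally, and so $\varphi_x$ is an exterior.

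For even $k$, the class $t(\varphi_x)-t(\varphi_0)$ is divisible by $\ell$. It is rationally zero by the definition of $Z$. So it vanishes.

(4) *The bordism obstruction vanishes.* Let $\varphi:X\to C$ be any exterior. Consider the Mayer–Vietoris sequence of $T\cup_XC\simeq S^m$ in framed bordism. It shows that exactly one element $\rho(\varphi)\in\Omega^{fr}_{m-1}(X)$ has fundamental class $[X]$ and is killed by both $\pi_*$ and $\varphi_*$. Since $\varphi_0$ comes from an element of $E(\Theta)$, we have $\rho(\varphi_0)=[X,\theta]$.

The element $\rho(\varphi_x)$ dies in $C_x$, and hence in $B_\ell$. By Lemma 5.1 it dies already in $C_0$. By uniqueness, $\rho(\varphi_x)=\rho(\varphi_0)=[X,\theta]$.

Therefore $\varphi_{x*}[X,\theta]=0$. By Lemma 4.1(b), $\varphi_x$ is equivalent to the exterior of an element of $E(\Theta)$. The invariant of that element is the class of $x$. ∎

## 6. The finiteness criterion

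In this section we deduce Theorem 1.1 from Theorem 2.1. First we compare embeddings of $N$ with embeddings of $T$.

**Lemma 6.1.** *Suppose that $N$ embeds into $S^m$. If condition* (a) *of Theorem 1.1 holds, then $E^m(N)$ is infinite. If it fails, then $E^m(N)$ is infinite if and only if $E(\Theta)$ is infinite for some $\Theta$.*

*Proof.* We use the following facts about a finite complex $N$ and a simply connected space $Y$ of finite type [HMR75; MP12, Ch. 6]. The map $[N,Y]\to[N,Y_{\mathbb Q}]$ has finite fibres. The fundamental groups of $\operatorname{Map}(N,Y)$ are finitely generated nilpotent, and their rationalizations are the fundamental groups of $\operatorname{Map}(N,Y_{\mathbb Q})$.

Rationally, $BSO_k$ is a product of Eilenberg–MacLane spaces. The factors correspond to the classes $p_i$ with $i<k/2$ and, for even $k$, to the Euler class. The normal bundle of an embedding has prescribed rational Pontryagin classes and zero Euler class. So only finitely many bundles $\nu$ occur.

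Fix $\nu$, and let $\mathcal G=\pi_1(\operatorname{Map}(N,BSO_k),\nu)$ be the group of homotopy classes of its oriented automorphisms. By the uniqueness of tubular neighborhoods, the part of $E^m(N)$ with normal bundle $\nu$ is
$$\Big(\bigsqcup\nolimits_\Theta E(\Theta)\Big)\Big/\mathcal G,$$
where $\Theta$ runs over the normal data with bundle $\nu$.

These data form a torsor over the group $[N,SO]\oplus H^{k-1}(N;\mathbb Z)$. Here and below the summand $H^{k-1}$ is omitted for odd $k$. An element of $\mathcal G$ acts by a translation, given by its stable class and by the Euler class of its mapping torus over $N\times S^1$. After rationalization this homomorphism is, up to nonzero factors, the inclusion
$$\bigoplus_{i<k/2}H^{4i-1}\oplus H^{k-1}\ \subset\ \bigoplus_{i\ge1}H^{4i-1}\oplus H^{k-1}.$$
The relation $p_{k/2}=e^2$ contributes nothing, because $e(\nu)=0$.

Thus the stabilizers are finite. If (a) fails, there are also only finitely many orbits, and the second assertion follows.

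Suppose that (a) holds. Take an embedding of $T$ with framing $\theta$ and exterior $\varphi$. Changing $\theta$ by an element of the kernel of $J:[N,SO]\to[N,SG]$ does not change $[X,\theta]$. This kernel has finite index, because $[N,SG]$ is finite. By Lemma 4.1(b), all the resulting normal data are realized by embeddings. They lie in infinitely many $\mathcal G$-orbits. ∎

*Proof of Theorem 1.1.* By assumption $p=0$. By Lemma 6.1 we may suppose that (a) fails. If $Z=\{0\}$, then every $E(\Theta)$ is finite by Theorem 2.1(a), and so $E^m(N)$ is finite.

Suppose that $Z$ contains a point $x\ne0$. Since $N$ embeds, some $E(\Theta)$ is nonempty. Let $x_0$ represent the invariant of one of its elements, and let $\Gamma$ be the lattice from Theorem 2.1(b). Take a sufficiently divisible integer $d>0$.

If $x_0\ne0$, then $\lambda*x_0\in x_0+\Gamma$ for all positive integers $\lambda\equiv1\pmod d$. If $x_0=0$, then $\lambda*x\in\Gamma$ for all positive multiples $\lambda$ of $d$. In both cases Lemma 3.3 gives infinitely many classes in the image of $\chi$. So $E(\Theta)$ is infinite, and hence so is $E^m(N)$. ∎

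## 7. Hilbert's tenth problem

In this section we prove Theorem 1.2. We choose the homology of $N$ so that $Z$ becomes the set of classes with zero square in a single cohomology group. Then we realize an arbitrary squaring map.

Put $q=k-2$. Given an integer $a$, put
$$\delta=m-3a,\qquad j=a-k+1,\qquad c=n-2a,\qquad b=n-j=m-1-a.$$

**Lemma 7.1.** *For each admissible pair $(n,m)$ there is an even number $a$ such that*

(i) *$3\le\delta<q$ and $j\ge2$;*

(ii) *none of $j,c,a,n-a,2a,b,n$ is both at least $2k-1$ and congruent to $3$ modulo $4$;*

(iii) *modulo $q$ we have $a\notin\{0,1,2,3\}$, $a+\delta\notin\{1,2,3,4\}$ and $a-\delta\notin\{-1,0\}$;*

(iv) *$k$ is even, or $3q+a\notin\{m-3,m-4\}$.*

Note that $c=j+\delta-1=a+\delta-q-2$. So (i) implies
$$2\le j<c<c+1<a<n-a<2a<b<n.$$

*Proof.* For $(n,m)=(29,39)$ take $a=12$. Then $q=8$, $\delta=3$, and the numbers in (ii) are $3,5,12,17,24,26,29$. All the conditions hold.

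Otherwise, choose an even residue of $a$ modulo 4 for which $b\not\equiv3\pmod4$. There are five numbers $a$ with this residue and with $3\le\delta\le62$. They all satisfy (i), because $q\ge68$ and $3a\ge3k+8$.

They also satisfy (ii). If $n\equiv2\pmod4$, only $j$ and $b$ can be odd, and $j\equiv3$ is equivalent to $b\equiv3$. If $n\le3k$, then $n-a\le(5k+62)/3<2k-1$, so only $2a$, $b$ and $n$ matter.

For two distinct candidates, the values of $a$, $a+\delta$ and $a-\delta$ differ by $4i$, $8i$ and $16i$ respectively, where $1\le i\le4$. None of these differences lies within 3 of a multiple of $q$. So each of the three conditions in (iii) excludes at most one candidate, and so does (iv). At least one candidate remains. ∎

Fix such a number $a$.

**Lemma 7.2.** *Suppose that $p=0$, that the rational homology of $N$ is concentrated in degrees $0,j,c,a,n-a,2a,b,n$, and that $H_j(N;\mathbb Q)$ is one-dimensional. Then there is a linear isomorphism $\mathcal T^1\cong H^a$ that takes $Z$ onto $\{\xi:\xi^2=0\}$.*

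*Proof.* The kernel of $V\otimes L\to L$ splits according to the degrees of the letters that occur in a tensor. We find its summands in degrees
$$m-3=3(a-1)+\delta\qquad\text{and}\qquad m-4=3(a-1)+\delta-1.$$
Write the degree of each letter as $(a-1)\cdot\text{size}+\text{excess}$, according to the table.

| letter from | $H_0$ | $H_j$ | $H_c$ | $H_a$ | $H_{n-a}$ | $H_{2a}$ | $H_b$ |
|---|---|---|---|---|---|---|---|
| size | 0 | 1 | 1 | 1 | 2 | 2 | 2 |
| excess | $q$ | $0$ | $\delta-1$ | $q+1$ | $\delta$ | $q+2$ | $q+\delta+1$ |

Recall that $3\le\delta<q\le a-3$. Let $y$ generate $H_j$.

*Total size at least 4.* The degree is too large.

*Total size 3.* The total excess must be $\delta$ or $\delta-1$, respectively. In degree $m-3$, the letters must be $y$ and one letter from $H_{n-a}$. In degree $m-4$, they must be $y$, $y$ and one letter from $H_c$.

*Total size 2.* The total excess must be $a+\delta-1$ or $a+\delta-2$. But modulo $q$ it is one of $0,1,2,\delta-1,\delta,\delta+1,2\delta-2$. This contradicts Lemma 7.1(iii).

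*Total size at most 1.* The letters are $i$ copies of $\mu$ and one more letter $v$, possibly also equal to $\mu$. There are no nonzero brackets of length $i$ in $\mu$ alone if $i\ge3$, or if $i=2$ and $k$ is even. In these cases the summand of $V\otimes L$ is zero for $v=\mu$. For other $v$ it consists of the tensors $\mu\otimes\operatorname{ad}_\mu^{i-1}v$, on which the bracket is injective. In the remaining cases, either the degree is less than $m-4$, or $k$ is odd and the degree is $3q+a$. The latter is excluded by Lemma 7.1(iv).

Thus $\mathcal T^1$ is concentrated in weight 1. It consists of the elements
$$x=\xi\otimes y+\eta\otimes u,$$
where $\xi\in H^a$ is arbitrary, $\eta\in H^b$ is Poincaré dual to $y$, and $u\in H_{n-a}$ is Poincaré dual to $\pm\xi$. These elements have no component in $H^{k-1}\otimes\mu$.

The space $\mathcal T^2$ is concentrated in weight 2. Its elements, viewed in $V\otimes L$, have the form $v\otimes[y,y]+y\otimes[y,v']$ with $v,v'\in H_c$. If $v=0$, then $[y,[y,v']]=0$, and so $v'=0$. Hence an element of $\mathcal T^2$ is determined by its component in $H^{2a}\otimes L$.

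Let $z_1=(\partial,\alpha,t\beta)\in\mathcal H^1$ represent $x$. Then $\kappa(x)$ is the class of the cocycle $\frac12[z_1,z_1]$. Its image in $H\otimes L$ is $\partial x+\frac12[x,x]$. The first term has components only in $H^a\otimes L$ and $H^b\otimes L$. So the component of $\kappa(x)$ in $H^{2a}\otimes L$ is $\pm\frac12\xi^2\otimes[y,y]$. Since $y$ has odd degree $a-1$, we have $[y,y]\ne0$. The lemma follows. ∎

**Lemma 7.3.** *For any integral quadratic forms $Q_1,\dots,Q_s$ in $r$ variables there is a closed simply connected $n$-manifold $N\subset\mathbb R^{n+2}$ with trivial normal bundle, and with homology as in Lemma 7.2, whose squaring map $H^a\to H^{2a}$ is $(Q_1,\dots,Q_s)$ in suitable bases.*

*Proof.* We use surgery on Borromean rings, as in Sullivan's realization of cup products by 3-manifolds [Sul75]. The Borromean rings in $\mathbb R^a\times\mathbb R^a\times\mathbb R^c=\mathbb R^n$ are the spheres
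$$\{x=0,\ |y|^2+\tfrac14|z|^2=1\},\quad\{y=0,\ |z|^2+\tfrac14|x|^2=1\},\quad\{z=0,\ |x|^2+\tfrac14|y|^2=1\}.$$
The first two bound disjoint discs. In their complement the third represents, up to sign, the Whitehead product of their meridians [Hae62]. All three have codimension at least 3.

Write each $Q_l$ as a sum of monomials $\pm x_ix_{i'}$. For each monomial place Borromean rings in a separate ball of $S^n$, and label them $A_i,A_{i'},B_l$. Orient the third ring according to the sign of the monomial. For each label add one split unknotted sphere of the appropriate dimension, so that every label occurs. Join the spheres with the same label by tubes along general position arcs, forming a single sphere. Finally, add a split unknotted sphere of dimension $b-1$.

Each component of the resulting link bounds a smooth disc, and $A_1,\dots,A_r$ bound disjoint discs. In the complement of the $A_i$, the sphere $B_l$ represents the sum of the Whitehead products $\pm[\iota_i,\iota_{i'}]$ of meridians, taken over the monomials of $Q_l$. Indeed, the homotopies inside the balls have dimension $2a\le n-2$, so they miss the arcs.

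Parametrize and frame each component by means of its spanning disc. Attach handles to $D^{n+1}$ along the link, call the result $W$, and put $N=\partial W$. All the attaching spheres have dimensions between 2 and $n-3$, so $N$ is simply connected.

In $W\times[0,1]$ the attaching spheres can be moved to different levels of $S^n\times[0,1]$, where they bound disjoint framed discs. So $W\times[0,1]$ is a boundary connected sum of products of spheres and discs. It therefore embeds into $\mathbb R^{n+2}$, and $N$ embeds there with trivial normal bundle.

Surgery on all the components except the $B_l$ gives
$$N_1=\#_r(S^a\times S^{n-a})\ \#\ (S^j\times S^b).$$
Let $Y$ be the trace of the remaining surgeries. Up to homotopy, $Y$ is obtained from $N_1$ by attaching $s$ cells of dimension $2a$, and from $N$ by attaching $s$ cells of dimension $c+1$. Since $H_c(Y)=H_{c+1}(Y)=0$, we get $H_c(N)=\mathbb Z^s$, and $H_i(N)\cong H_i(Y)$ for all $i\ne c$.

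The $2a$-cells are attached by the above sums of Whitehead products. So the square of the class with coordinates $x_1,\dots,x_r$ in $H^a(Y)$ takes the value $\pm2Q_l(x)$ on the $l$-th cell. Rescaling the basis of $H^{2a}$ completes the proof. ∎

*Proof of Theorem 1.2(a).* Take $N$ from Lemma 7.3. It embeds into $S^m$, and its Pontryagin classes vanish. Condition (a) of Theorem 1.1 fails by Lemma 7.1(ii). By Lemma 7.2, condition (b) says that the forms have a common nontrivial rational zero. ∎

The reduction of Hilbert's tenth problem over $\mathbb Q$ to homogeneous equations is known; see [Mat93, §7.4]. We include a proof of the version we need.

**Lemma 7.4.** *From $f\in\mathbb Z[x_1,\dots,x_d]$ one can compute integral quadratic forms that have a common nontrivial rational zero if and only if $f$ has a rational zero.*

*Proof.* Let $\hat f(x_0,\dots,x_d)$ be the homogenization of $f$. Consider the system
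$$\hat f=0,\qquad x_0^2+\dots+x_d^2\le1,\qquad2-x_0^2\le u^2\le2.$$
A rational $u$ satisfying the last condition exists exactly when $x_0\ne0$. So the system is solvable over $\mathbb Q$ if and only if $f=0$ is.

By Lagrange's theorem, each inequality can be replaced by an equation with four new squares. Introduce new unknowns for monomials in the $x_i$, so that all the equations have degree at most 2. Let $y_1,\dots,y_e$ be all the unknowns. Every real solution satisfies $|y_i|\le2$. So we can add the equation
$$y_1^2+\dots+y_e^2+w_1^2+\dots+w_4^2=4e$$
without changing solvability over $\mathbb Q$.

Homogenize all the equations to degree 2 by a new unknown $y_0$. By the last equation, every nontrivial rational solution has $y_0\ne0$. ∎

*Proof of Theorem 1.2(b).* We use the fact that first-order properties of semialgebraic sets are decidable, and that their components and triangulations are computable [BPR06].

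(1) *From polynomials to manifolds.* Given $f$, compute the forms of Lemma 7.4. The manifold of Lemma 7.3 is the regular zero set of a map from its tubular neighborhood to $\mathbb R^2$. Approximate this map by rational polynomials in the $C^1$ sense. Then a diffeomorphic copy of the manifold is a compact component of the zero set of two integer polynomials on $\mathbb R^{n+2}$, along which their differentials are independent.

Enumerate all such components and triangulate them. Keep those whose Betti numbers are as in Lemma 7.2. For each of them, search in parallel for a proof that its fundamental group is trivial, and for rational bases in which its squaring map is $(Q_1,\dots,Q_s)$. The search terminates. By the proof of part (a), the manifold found has infinite $E^m(N)$ if and only if $f$ has a rational zero.

(2) *From manifolds to polynomials.* A closed orientable $n$-manifold in $\mathbb R^{n+2}$ has trivial normal bundle, so Theorem 1.1 applies. The following argument works for every $(n,m)$ and every $N$ covered by that theorem.

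Triangulate $N$ and check condition (a). If it holds, output any solvable equation. Otherwise compute $\kappa$ as follows.

The spaces $\mathfrak g^i(w)$ have computable bases, in which $D$ and $\Phi$ are computable. Cohomology classes of forms are computed by integration, and primitives of exact forms are found by enumeration. So the proof of Lemma 3.1 yields explicit bases of $\mathcal H^1$ and $\mathcal H^2$. Let $\mathcal B$ be spanned by those basis vectors whose image under $D$ is independent of the images of the preceding ones. The decomposition of any given element is then found by enumeration. So the finite recursion that defines $\kappa$ is effective.

Let $\kappa_1=\dots=\kappa_e=0$ be all the equations of $Z$, in coordinates $x_i$. Condition (b) is equivalent to the rational solvability of
$$\sum\kappa_l(x)^2+\Big(1-u\sum x_i^2\Big)^2=0.$$
Clearing denominators completes the reduction. ∎

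## 8. Concluding remarks

**The linear range.** A nonzero value of $\kappa$ involves at least three letters, of total degree $m-4$. This requires $m-4\ge3(k-2)$, that is, $n\ge2k-2$. So for $n\le2k-3$ we have $\kappa=0$, and also $p=0$. In this range finiteness for an embeddable manifold is decided by its Betti numbers. Thus the bound $n\ge2k+70$ in Corollary 1.3 is sharp up to the additive constant.

**Knots.** For $N=S^n$ we have $V=\mathbb Q\mu$. Then $Z\ne\{0\}$ exactly when $k$ is odd and $n=2k-3$; the nonzero point is $\mu\otimes[\mu,\mu]$. Together with condition (a), this recovers Haefliger's criterion quoted in §1.

**Further investigation.**

(i) *The inhomogeneous case.* If $k$ is odd and $\bar p_{(k-1)/2}(N)\ne0$, then Theorem 2.1 and Lemma 6.1 remain valid. But the scaling of Lemma 3.3 is lost, and we do not obtain a finiteness criterion. The equation $u^2=\sigma(N)$ for 4-manifolds in $S^7$ [BH70] suggests that integer points replace rational ones here.

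(ii) *Small dimensions.* We made no attempt to optimize the constant 70. What is the smallest codimension in which Theorem 1.2 holds? Is finiteness decidable in codimension 3 for stably parallelizable manifolds given with an embedding?

(iii) *Other manifolds.* It would be interesting to extend Theorem 2.1 to disconnected and to non-orientable manifolds.

## Appendix. Surgery on the exterior

We prove Lemma 4.1, using two theorems from [Br72, Ch. II].

- Consider a degree one normal map to a simply connected Poincaré pair of dimension $d\ge5$ that is a homotopy equivalence on the boundary. It is normally bordant, relative to the boundary, to a homotopy equivalence if and only if its obstruction in $L_d(\mathbb Z)$ vanishes.
- For $d\ge6$, every obstruction is realized by a framed manifold bounded by a homotopy sphere, mapped to $(D^d,S^{d-1})$.

Note that $m\ge6$. Replace $C$ by the mapping cylinder of $\varphi$. Since $T\cup_XC\simeq S^m$, duality in $S^m$ and in $T$ shows, by the five lemma, that $(C,X)$ is an $m$-dimensional Poincaré pair.

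*Proof of* (b). The actual exterior of an embedding is a framed null-bordism of $X$ over $C$. This proves necessity.

Conversely, a framed null-bordism is a degree one normal map $(W,X)\to(C,X)$. Take its connected sum, in the collar of $X$, with a framed manifold that realizes the opposite obstruction. After surgery we obtain a framed manifold $W'$ with boundary $X\sqcup\Sigma$, where $\Sigma$ is a homotopy sphere. It is homotopy equivalent, under $X$, to $C$ with an open disc removed from the collar.

The manifold $T\cup_XW'$ is contractible and has simply connected boundary. So it is diffeomorphic to $D^m$. Embed it into $S^m$, preserving orientation. The resulting embedding of $T$ has exterior $W'\cup D^m\simeq C$. It induces $\theta$, because $\theta$ extends over the disc $T\cup_XW'$.

*Proof of* (a). Let $g$ be one of the embeddings in question, and let $C_g$ be its exterior. Choose an equivalence $C_g\to C$ under $X$, and deform the framing of $S^m$ so that it equals $\theta$ on $T$. Then $C_g$ is a framed null-bordism of $X$ over $C$.

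The bordism classes of such null-bordisms, relative to $X$, form a torsor over $\Omega^{fr}_m(C)$. This group is finite, since $H_m(C;\mathbb Q)=0$. So it suffices to show that $g$ and $g'$ are isotopic whenever $C_g$ and $C_{g'}$ are bordant.

A bordism between them is a normal map to $C\times[0,1]$ that is a homotopy equivalence on the boundary. Kill its obstruction by a boundary connected sum at an interior point of $C_{g'}$. Surgery then gives an $h$-cobordism, relative to $X$, between $C_g$ and $C_{g'}\#\Sigma$ for some homotopy $m$-sphere $\Sigma$.

By the $h$-cobordism theorem there is an orientation-preserving diffeomorphism $S^m\#\Sigma\to S^m$ that takes $g'$ to $g$. Restrict it to the disc in $S^m$ complementary to the site of the connected sum. This disc contains $g'T$. By the disc theorem, the restriction is isotopic to the inclusion. Hence $g'$ is isotopic to $g$. ∎
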